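\documentclass[11pt,oneside]{amsbook}
\usepackage{amssymb}

\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\II}{\mathcal{I}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Discrete Scattering Theory for Short Product Formulas of High Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\chapter{Introduction}

Splitting methods for differential equations and Trotter circuits for quantum simulation rest on the same approximation problem. One must approximate $e^{A_1+\dots+A_m}$ by a short product of exponentials $e^{cA_j}$, with coefficients that do not depend on the operators. Such a product is called a \textit{product formula} (see Section \ref{sec:formulas}). Formulas of every order $N$ have been available since the work of Creutz and Gocksch \cite{CG}, Suzuki \cite{Suzuki} and Yoshida \cite{Yoshida}. However, every construction known to us uses a number of factors which is exponential in $N$. This is also what a count of equations suggests, since for two operators there are about $2^{N+1}/N$ order conditions. The best lower bound known to us is only linear. In this paper we show that the exponential growth is unnecessary. We construct real formulas of order $N$ with $N^{\log_2N+O(1)}$ factors, and complex formulas of accuracy $\epsilon$ with $(\log\frac1\epsilon)^{2+o(1)}$ factors.

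The hard pulse picture used below comes from Magland's thesis on NMR pulse design \cite{Magland}. There a train of hard pulses is treated as a scattering problem in its own right, governed by the analyticity of its normalized solutions. One does not refine a discretization until it is accurate. One asks which hard pulse has the required scattering data. A product formula can be viewed as a hard pulse in this sense, and accurate formulas then correspond to pulses which are almost reflectionless. The Marchenko equations of \cite{Magland} are not needed.

The present chapter sets up the problem. The theorems are stated in Sections \ref{sec:main real} and \ref{sec:main complex}, and Section \ref{sec:algorithms} compares the constructions with earlier ones. Chapter \ref{cha:theory} contains the proofs. Chapter \ref{cha:applications} applies the real formulas to Hamiltonian simulation and to geometric integration.

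Surveys of splitting methods can be found in \cite{MQ} and \cite{BCM}.

\section{Product formulas}\label{sec:formulas}

Let $A_1,\dots,A_m$ be non-commuting variables, and put $H=A_1+\dots+A_m$. A \textit{product formula} with $K$ \textit{factors} is an expression
\[
W=e^{c_1A_{j_1}}e^{c_2A_{j_2}}\cdots e^{c_KA_{j_K}},\qquad c_i\in\CC.
\]
It is \textit{real} if every $c_i$ is real. Its \textit{weight} is
\[
\Lambda(W)=\max_{1\le j\le m}\ \sum_{i:\,j_i=j}|c_i|.
\]
We write $W(t)$ for the formula obtained by replacing each $A_j$ with $tA_j$. Both $W(t)$ and $W(t)^{-1}$ are product formulas with $K$ factors and weight $|t|\Lambda(W)$. The weight of a product of formulas is at most the sum of their weights.

We say that $W$ has \textit{order} $N$ if the formal power series $W-e^H$ has no terms of degree $N$ or less. We say that $W$ has \textit{accuracy} $\epsilon$ if
\[
\|W-e^H\|\le\epsilon
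\]
whenever $A_1,\dots,A_m$ lie in a complex unital Banach algebra and $\sum_j\|A_j\|\le1$.

\section{The problem of product formula design}

The cost of a formula is its number of factors, and there are two basic questions. How fast must the cost grow with the order? How fast must it grow with $1/\epsilon$?

The known answers are linked. Repeating a formula of order $N$ with $e^{O(N)}$ factors over short steps, and optimizing in $N$, gives accuracy $\epsilon$ with
\begin{equation}\label{eq:old}
m\exp\Bigl(O\bigl(\sqrt{\log(1/\epsilon)}\bigr)\Bigr)
\end{equation}
factors, as in Berry, Ahokas, Cleve and Sanders \cite{BACS}. We know of no better bound, even with complex coefficients. Since \eqref{eq:old} exceeds every power of $\log(1/\epsilon)$, product formulas are regarded as unsuited to high precision. Polylogarithmic cost has been reached by leaving the class, for instance by taking linear combinations of products \cite{BCCKS,LKW} or by quantum signal processing with auxiliary qubits \cite{LC}.

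\section{Examples}

The Lie--Trotter formula and its adjoint,
\[
S(t)=e^{tA_1}\cdots e^{tA_m},\qquad \tilde S(t)=S(-t)^{-1}=e^{tA_m}\cdots e^{tA_1},
\]
have order $1$. The Strang formula $S(\frac12)\tilde S(\frac12)$ has order $2$. All the formulas in this paper are compositions of $S$ and $\tilde S$, with step sizes independent of $m$.

In NMR, let $A_1$ generate the free precession at a given frequency and let $A_2$ generate the rotation caused by a constant transverse field. Then $e^H$ describes a constant soft pulse. The Lie--Trotter formula is its hard pulse approximation, whose error is studied in \cite[Appendix B]{Magland}.

\section{Main results: real coefficients}\label{sec:main real}

Real coefficients are required when the factors must be unitary or symplectic. The next theorem is proved in Section \ref{sec:proof real}.

\begin{thm}\label{thm:real}
Let $m\ge1$.\\
(a) For every $k\ge1$ there is a real product formula of order $2^k-1$ with at most $m\,2^{k^2+3k}$ factors and weight at most $2^{3k^2}$.\\
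(b) For every $N\ge1$ there is a real product formula of order $N$ with at most
\[
16\,m\,N^{5+\log_2N}
\]
factors.
\end{thm}

For large $N$ these formulas satisfy exponentially many more order conditions than they have coefficients. The bound on the weight converts the theorem into the following improvement of \eqref{eq:old}, which is proved in Section \ref{sec:simulation}.

\begin{cor}\label{cor:simulation}
Let $A_1,\dots,A_m$ be bounded skew-adjoint operators on a Hilbert space with $\sum_j\|A_j\|\le\beta$. Let $t,\epsilon>0$ satisfy $\beta t/\epsilon\ge16$.\\
(a) There is a real product formula $U$, depending only on $m$, $\beta$, $t$ and $\epsilon$, such that $\|U-e^{tH}\|\le\epsilon$ and the number of factors is at most
\begin{equation}\label{eq:new}
m(1+\nu t)\exp\Bigl(O\bigl((\log\log(\beta t/\epsilon))^2\bigr)\Bigr),
\end{equation}
where $\nu=2\beta$. The implied constant is absolute.\\
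(b) Suppose also that, for some $\mu>0$ and all $q\ge1$,
\begin{equation}\label{eq:comm}
\sum_{l_0,\dots,l_q}\bigl\|[A_{l_q},\dots,[A_{l_1},A_{l_0}]\dots]\bigr\|\le q!\,\mu^q\beta.
\end{equation}
Then the same holds with $\nu=m\mu$, for a formula which also depends on $\mu$.
\end{cor}

We have not been able to decide whether polynomially many real factors suffice for order $N$.

\section{Main results: complex coefficients}\label{sec:main complex}

With complex coefficients the cost is polylogarithmic. The proof is in Section \ref{sec:proof complex}.

\begin{thm}\label{thm:complex}
There are absolute constants $C$ and $\epsilon_0>0$ with the following properties.\\
(a) For every $m\ge1$ and $0<\epsilon<\epsilon_0$ there is a product formula of accuracy $\epsilon$ with at most
\[
C\,m\,\bigl(\log\tfrac1\epsilon\bigr)^2\bigl(\log\log\tfrac1\epsilon\bigr)^2
\]
factors and weight at most $C\log\log\log\frac1\epsilon$.\\
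(b) If $m\ge2$, a formula with $K$ factors has order at most $K$, and it cannot have accuracy better than $2^{-K-1}/(K+1)!$.
\end{thm}

Part (b) is a standard propagation bound of the kind used in \cite{BACS}, included for comparison. It forces $K\ge c\log\frac1\epsilon/\log\log\frac1\epsilon$. Thus the least number of factors lies between the powers $1-o(1)$ and $2+o(1)$ of $\log\frac1\epsilon$. The formulas in part (a) satisfy the order conditions only up to an error of at most $\epsilon$; no exact order is claimed for them.

\section{Algorithms}\label{sec:algorithms}

We compare three ways of producing accurate formulas: the classical recursion, the doubling recursion, and the analytic pulse.

\subsection{The classical recursion}

The input is a symmetric formula $W$ of order $2n$. The output is $W(a)W(1-2a)W(a)$, where $2a^{2n+1}+(1-2a)^{2n+1}=0$, and it has order $2n+2$ \cite{CG,Suzuki,Yoshida}. Variants use five real steps \cite{Suzuki} or complex steps \cite{CCDV,HO}. Each application multiplies the cost by a constant and adds a constant to the order, which is the source of the exponential growth. Numerical solution of the order conditions gives far shorter formulas of low order \cite{BCM}, but no bound for general $N$.

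\subsection{The doubling recursion}

The input is any real formula of order $p-1$, where $p\ge2$. The output has order $2p-1$ and uses at most $12p^2$ copies of the input. The reason is that the errors of the copies combine linearly in all degrees below $2p$, so they can be cancelled without knowing what they are.

Several ingredients have precedents. McLachlan used Gaussian quadrature to remove the terms linear in a small perturbation \cite{McL95}, and studied compositions of methods which already have high order \cite{McL02}. Writing the error as an integral of its defect is standard \cite{AKT}. Signed sums over Chebyshev points occur in Uhrig's decoupling sequences \cite{Uhrig}. The Solovay--Kitaev algorithm \cite{DN} also improves an error geometrically in the exponent, but its output depends on the matrices and its cost on their dimension. What is new here is a closed composition, with explicit real coefficients, which cancels the entire linearized error.

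\subsection{The analytic pulse}

This construction is not recursive. The step sizes are samples of functions analytic in a half plane. A long pulse of this kind is almost reflectionless, and we arrange that the long tails of consecutive pulses cancel.

The first phenomenon is related to Birkhoff's periodic connection matrices for difference equations \cite{Birkhoff}, and to the absence of reflection from media which are analytic in a half plane \cite{HAL}. Our cutoffs decay doubly exponentially, as in the quadrature of Takahasi and Mori \cite{TM}.

\chapter{Scattering theory}\label{cha:theory}

\section{Preliminaries}

\subsection{Formal power series}

Let $\II_p$ denote the ideal of formal series in $A_1,\dots,A_m$ with no terms of degree less than $p$. If $W$ has order $p-1$, then
\begin{equation}\label{eq:E}
W(t)=e^{tH}\bigl(1+E(t)\bigr),\qquad E(t)=\sum_{d\ge p}t^dE_d,
\end{equation}
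with $E_d$ homogeneous of degree $d$. For $X,Y\in\II_p$ we have
\begin{equation}\label{eq:linear}
(1+X)(1+Y)\equiv1+X+Y,\qquad(1+X)^{-1}\equiv1-X\pmod{\II_{2p}}.
\end{equation}

\subsection{A differentiation rule with unit weights}

A product formula can be multiplied by another one or by its inverse, but it cannot be raised to a real power. We therefore need a rule for the derivative in which every weight is $1$ or $-1$.

\begin{lem}\label{lem:rule}
For every $n\ge1$ there are real numbers $a_1,\dots,a_n,b_1,\dots,b_n$ in $[-2n^2,2n^2]$ such that
\[
\sum_{j=1}^n\bigl(\phi(wa_j)-\phi(wb_j)\bigr)=w\,\phi'(0)
\]
for every $w\in\RR$ and every polynomial $\phi$ of degree at most $n$ with coefficients in a vector space.
\end{lem}

\begin{proof}
Let $Q$ be the Chebyshev polynomial of degree $n$, and let $Q_d$ be the quotient of $Q$ on division by $x^d$. By Taylor's theorem, $Q_d(x)=Q^{(d)}(\xi)/d!$ for some $\xi$ between $0$ and $x$. Fact \ref{fac:markov} then gives $|Q_d|\le n^{2d}$ on $[-1,1]$.

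Put $\eta=1/(2n^2)$ and
\[
\tilde Q=\sum_{d=0}^n\frac{(-\eta)^d}{d!}\,Q_d.
\]
On $[-1,1]$ we have $|\tilde Q-Q|\le e^{1/2}-1<1$. Since $Q$ takes the values $\pm1$ alternately at $n+1$ points of this interval, $\tilde Q$ has $n$ zeros $\alpha_1,\dots,\alpha_n$ in it. Let $\beta_1,\dots,\beta_n\in[-1,1]$ be the zeros of $Q$.

Now $\tilde Q$ is the polynomial part of the Laurent expansion of $Q(x)e^{-\eta/x}$ at infinity. Hence $\tilde Q/Q=e^{-\eta/x}+O(x^{-n-1})$, and taking logarithms gives
\[
\sum_{d\ge1}\frac1{d\,x^d}\sum_{j=1}^n(\alpha_j^d-\beta_j^d)=\frac\eta x+O(x^{-n-1}).
\]
Set $a_j=\alpha_j/\eta$ and $b_j=\beta_j/\eta$. Then $\sum_j(a_j^d-b_j^d)$ equals $1$ for $d=1$, and it vanishes for $d=0$ and for $2\le d\le n$. This proves the identity for monomials, and hence for all $\phi$.
\end{proof}

\section{The scattering matrix of a composition}

Let $W$ be a product formula and let $c_1,\dots,c_r$ be step sizes. For any numbers $x_0,\dots,x_r$,
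\begin{equation}\label{eq:scattering}
e^{-x_rH}\,W(c_r)\cdots W(c_1)\,e^{x_0H}=v_r\cdots v_1,\qquad v_n=e^{-x_nH}W(c_n)e^{x_{n-1}H}.
\end{equation}
The natural choice is the elapsed time, $x_n=x_{n-1}+c_n$. Then \eqref{eq:scattering} is the composition with its free evolution removed at both ends, and we call it the \textit{scattering matrix}. It corresponds to the discrete scattering transform of \cite[Appendix E]{Magland}, with $\ad H$ in the role of the frequency. The composition is exact precisely when its scattering matrix is $1$, that is, when the pulse is reflectionless.

In the notation of \eqref{eq:E}, we have $v_n=1+e^{-x_{n-1}\ad H}E(c_n)$. Modulo $\II_{2p}$ the scattering matrix is therefore a Fourier sum, as in the Euclidean case of that appendix. The real construction inverts this linear transform exactly. The complex construction controls the full product \eqref{eq:scattering} by analytic continuation.

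\section{Derivation of the doubling recursion}\label{sec:doubling}

Let $W$ be a real formula of order $p-1$, with $p\ge2$. For real $y$ and $s$, consider the composition
\[
L(y,s)=W(y+s)^{-1}W(s)W(y),
\]
whose total elapsed time is zero. Put $n=2p-1$ and take $a_j,b_j$ from Lemma \ref{lem:rule}. Let $y_1,\dots,y_p$ and $w_1,\dots,w_p$ be the nodes and weights of Gaussian quadrature on $[0,1]$ (Fact \ref{fac:gauss}). The \textit{doubling recursion} is
\begin{equation}\label{eq:doubling}
W^+=W\ \prod_{i=1}^p\ \prod_{j=1}^nL(y_i,w_ia_j)\,L(y_i,w_ib_j)^{-1}.
\end{equation}

\begin{prop}\label{pro:doubling}
The real formula $W^+$ has order $2p-1$. It has at most $12p^2$ times as many factors as $W$, and $\Lambda(W^+)\le2^7p^3\Lambda(W)$.
\end{prop}

\begin{proof}
We work modulo $\II_{2p}$. By \eqref{eq:E} and \eqref{eq:linear}, $L(y,s)\equiv1+F(y,s)$, where
\[
F(y,s)=E(y)-E(y+s)+e^{-yH}E(s)e^{yH}\in\II_p.
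\]
In the quotient, $E(t)$ is a polynomial in $t$ of degree at most $n$. So $F(y,s)$ is a polynomial in $s$ of degree at most $n$. Since $p\ge2$ we have $E'(0)=0$, and therefore
\[
\partial_sF(y,0)=-E'(y).
\]
By \eqref{eq:linear} and Lemma \ref{lem:rule},
\[
\prod_{j=1}^nL(y_i,w_ia_j)L(y_i,w_ib_j)^{-1}\equiv1-w_iE'(y_i).
\]
The quadrature is exact for $E'$, so $\sum_iw_iE'(y_i)\equiv E(1)-E(0)=E(1)$. Hence
\[
W^+\equiv e^H\bigl(1+E(1)\bigr)\bigl(1-E(1)\bigr)\equiv e^H.
\]

The number of copies of $W$ in \eqref{eq:doubling} is $1+6pn\le12p^2$. For $0\le y\le1$, the weight of $L(y,s)^{\pm1}$ is at most $2(1+|s|)\Lambda(W)$. Using $\sum_iw_i=1$ and $|a_j|,|b_j|\le2n^2$, we obtain
\[
\Lambda(W^+)\le(1+4pn+8n^3)\Lambda(W)\le(1+8p^2+64p^3)\Lambda(W)\le2^7p^3\Lambda(W).\qedhere
\]
\end{proof}

\section{Proof of the main result: real case}\label{sec:proof real}

We now deduce Theorem \ref{thm:real}.

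\textbf{Proof of part (a):} Start from $W_1=S(1)$, which has order $1$, weight $1$ and $m$ factors. Obtain $W_{j+1}$ from $W_j$ by Proposition \ref{pro:doubling} with $p=2^j$. Then $W_k$ has order $2^k-1$. Its number of factors is at most
\[
m\prod_{j=1}^{k-1}12\cdot4^j=m\,12^{k-1}2^{k(k-1)}\le m\,2^{k^2+3k}.
\]
Its weight is at most
\[
\prod_{j=1}^{k-1}2^{7+3j}=2^{7(k-1)+\frac32k(k-1)}\le2^{3k^2}.
\]

\textbf{Proof of part (b):} Put $\lambda=\log_2N$ and $k=\lfloor\lambda\rfloor+1$. Then $2^k-1\ge N$ and $k^2+3k\le\lambda^2+5\lambda+4$, so part (a) applies.

\section{Derivation of the analytic pulse}\label{sec:pulse}

For the rest of this chapter, $A_1,\dots,A_m$ lie in a complex unital Banach algebra and $\sum_j\|A_j\|\le1$. The letter $C$ and the symbol $O$ refer to absolute constants, which may change from line to line.

Let $\rho(s)=c_0e^{-\cosh s}$, with $c_0$ chosen so that $\int_\RR\rho=1$. Since $\cos1>\frac12$,
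\begin{equation}\label{eq:rho}
|\rho(s+iy)|\le c_0e^{-\frac12\cosh s}\qquad\text{for }s\in\RR,\ |y|\le1.
\end{equation}
We use $\rho$ twice. The first use is to smooth the logarithm. With the principal branch, define
\[
\ell(z)=\int_\RR\log(z+i-s)\,\rho(s-i)\,ds,\qquad\im z>-1.
\]

\begin{lem}\label{lem:ell}
The function $\ell$ is analytic for $\im z>-1$.\\
(i) If $\im z\ge-\frac12$, then $|\ell(z)-\log(z+i)|\le C/|z+i|$.\\
(ii) If $x\ge0$, then $\ell(-x)$ and $\ell(x)$ have the same real part, and
\[
|\ell(-x)-\ell(x)-i\pi|\le Ce^{-\frac12\cosh x}.
\]
\end{lem}

\begin{proof}
Analyticity follows from \eqref{eq:rho}. For (i), put $w=z+i$. If $u$ lies between $0$ and $s$, then $|w-u|\ge\frac12$, and so $|w|\le(1+2|s|)|w-u|$. It follows that
\[
|\log(w-s)-\log w|\le\frac{|s|(1+2|s|)}{|w|}.
\]
Now integrate, using \eqref{eq:rho} and $\int\rho(s-i)\,ds=1$.

For $\im z>0$ we can move the contour to get $\ell(z)=\int\log(z-s)\rho(s)\,ds$. Letting $z$ tend to a real point $x$ gives
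\[
\ell(x)=\int_\RR\log|x-s|\,\rho(s)\,ds+i\pi\int_x^\infty\rho(s)\,ds.
\]
As $\rho$ is even, $\ell(-x)-\ell(x)-i\pi=-2\pi i\int_x^\infty\rho$. This proves (ii).
\end{proof}

The second use is to form an approximate partition of unity in the variable $\ell$. Let $P$ be a large integer, and set
\[
\sigma=4P,\qquad R=\lceil\sigma\log(16P)\rceil,\qquad M=\lceil e^P\rceil.
\]
Then $R<M$ and $\cosh(R/\sigma)\ge8P$. For $k\in\ZZ$ define
\[
G(\lambda)=\frac1\sigma\,\rho\Bigl(\frac\lambda{i\sigma}\Bigr),\qquad
\Phi_k(\lambda)=ie^{-\lambda}G(\lambda+i\pi k),\qquad
f_k(z)=\frac1\sigma\,\Phi_k\bigl(\ell(z/\sigma)\bigr).
\]
Let $T_k=S$ for even $k$ and $T_k=\tilde S$ for odd $k$, so that
\begin{equation}\label{eq:adjoint}
T_{k+1}(-c)=T_k(c)^{-1}.
\end{equation}
The \textit{analytic pulse} is the product formula
\begin{equation}\label{eq:pulse}
\begin{aligned}
W&=B_{-R}B_{-R+1}\cdots B_R,\\
B_k&=T_k\bigl(f_k(R)\bigr)\,T_k\bigl(f_k(R-1)\bigr)\cdots T_k\bigl(f_k(-R)\bigr).
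\end{aligned}
\end{equation}
The number $M$ does not occur in \eqref{eq:pulse}. It is the length to which the blocks $B_k$ will be extended in the proof.

\section{Proof of the main result: complex case}\label{sec:proof complex}

Here we prove Theorem \ref{thm:complex}.

\textbf{Proof of part (a):} Take $P=\lceil2\log\frac1\epsilon\rceil$. The formula \eqref{eq:pulse} has $m(2R+1)^2=O(mP^2\log^2P)$ factors. By Proposition \ref{pro:pulse} below, it has weight $O(\log\log P)$ and accuracy $e^{-P/2}\le\epsilon$ once $\epsilon$ is small.

\textbf{Proof of part (b):} Let $e_{i,j}$ be the matrix units of size $K+2$. Take
\[
A_1=\tfrac12\sum_{i\text{ odd}}e_{i,i+1},\qquad A_2=\tfrac12\sum_{i\text{ even}}e_{i,i+1},
\]
and let the other $A_j$ vanish. Then $\sum_j\|A_j\|\le1$ and $A_1^2=A_2^2=0$. Every factor is bidiagonal, so a product of $K$ factors has $(1,K+2)$ entry zero. The same entry of $e^H$ is $2^{-K-1}/(K+1)!$, and it comes from the term of degree $K+1$. Both assertions follow.

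\medskip
In the lemmas below we use the convex region
\[
D=\{z:\ \im z\ge-\sigma/2,\ |z|\le3M\}.
\]
On $D$ we have $|z|+\sigma\le5|z+i\sigma|$. Consequently
\begin{equation}\label{eq:harmonic}
\sum_{|n|\le M}\frac1{|n+\zeta+i\sigma|}\le CP\qquad\text{if }|\re\zeta|\le\tfrac12,\ -\tfrac\sigma2\le\im\zeta\le M.
\end{equation}

\begin{lem}\label{lem:f}
For large $P$ the functions $f_k$ are analytic near $D$ and have the following properties.\\
(i) On $D$ we have $|f_k(z)|\le\kappa_k/|z+i\sigma|$, where
\[
\kappa_k=\frac C\sigma\,e^{-\frac14\cosh(\pi k/\sigma)}.
\]
In particular $\kappa_kP\le C$ and $\sum_k\kappa_k\le C$.\\
(ii) If $R<n\le M$, then $|f_k(-n)+f_{k+1}(n)|\le Ce^{-4P}$.\\
(iii) If $|z|=M+\frac12$ and $\im z\ge0$, then
\[
\sum_{|k|\le R}f_k(z)=\frac i{\pi z}\bigl(1+O(Pe^{-P})\bigr).
\]
\end{lem}

\begin{proof}
Let $z\in D$ and $\lambda=\ell(z/\sigma)$. Lemma \ref{lem:ell}(i) gives
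\begin{equation}\label{eq:lambda}
-C\le\re\lambda\le P+C\le\frac\sigma2,\qquad|\im\lambda|\le C,\qquad
\frac{e^{-\lambda}}\sigma=\frac{e^{O(\sigma/|z+i\sigma|)}}{z+i\sigma}.
\end{equation}
By \eqref{eq:rho} and the inequality $\cosh(a+b)\ge e^{-|b|}\cosh a$, for large $P$ we have
\begin{equation}\label{eq:G}
|G(\lambda+i\pi k)|\le\frac{c_0}\sigma\,e^{-\frac14\cosh(\pi k/\sigma)}.
\end{equation}
This proves (i).

For (ii), observe that $\Phi_{k+1}(\lambda)=-\Phi_k(\lambda+i\pi)$. With $x=n/\sigma$, this gives
\[
f_k(-n)+f_{k+1}(n)=\frac1\sigma\Bigl(\Phi_k\bigl(\ell(-x)\bigr)-\Phi_k\bigl(\ell(x)+i\pi\bigr)\Bigr).
\]
By \eqref{eq:rho}, the $\Phi_k$ are uniformly bounded on the strip $-C-1\le\re\lambda\le\sigma$. So their derivatives are uniformly bounded on $-C\le\re\lambda\le\sigma/2$. Now apply Lemma \ref{lem:ell}(ii), with $\cosh x\ge8P$.

For (iii), apply Fact \ref{fac:poisson} to $s\mapsto\rho(s+\lambda/(i\sigma))$ with $h=\pi/\sigma$. This is allowed by \eqref{eq:rho}, because $|\re\lambda|\le\sigma/2$. The result is
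\[
\sum_{k\in\ZZ}G(\lambda+i\pi k)=\frac1\pi+O(e^{-\sigma}).
\]
By \eqref{eq:G}, the terms with $|k|>R$ contribute at most $Ce^{-\frac18\cosh(\pi R/\sigma)}\le Ce^{-P}$. Finally, on the semicircle, \eqref{eq:lambda} gives $e^{-\lambda}/\sigma=z^{-1}(1+O(\sigma/M))$.
\end{proof}

Define the extended blocks and their elapsed times by
\[
\hat B_k=T_k\bigl(f_k(M)\bigr)\cdots T_k\bigl(f_k(-M)\bigr),\qquad
\tau_k=\int_{-M-\frac12}^{M+\frac12}f_k(x)\,dx.
\]
The next lemma says that each extended block is almost reflectionless.

\begin{lem}\label{lem:reflectionless}
For every $k$ we have $\|\hat B_k-e^{\tau_kH}\|\le Ce^{-P}$.
\end{lem}

\begin{proof}
We drop the index $k$. Let $\Theta$ be the primitive of $f$ on $D$ with $\Theta(0)=0$. Integrating along a segment and using Lemma \ref{lem:f}(i), we find that $|\Theta|\le C\kappa P\le C$. Following \eqref{eq:scattering}, put
\[
v(z)=e^{-\Theta(z+\frac12)H}\,T\bigl(f(z)\bigr)\,e^{\Theta(z-\frac12)H}.
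\]

Suppose that $|\re z|\le M+1$ and $-\sigma/4\le\im z\le M$. The disk of radius $\frac14(\im z+\sigma)$ about $z$ lies in $D$, and this radius is at most $\frac14|z+i\sigma|$. By Cauchy's estimate,
\[
|f'(z)|\le C\,\omega(z),\qquad\omega(z):=\frac\kappa{|z+i\sigma|\,(\im z+\sigma)}.
\]
Also $|f(z)|^2\le C\omega(z)$. If moreover $|\re z|\le M+\frac12$, then $\theta=\Theta(z+\frac12)-\Theta(z-\frac12)$ satisfies $|\theta-f(z)|\le C\omega(z)$. Fact \ref{fac:trotter} then gives $\|T(f(z))-e^{\theta H}\|\le C\omega(z)$, and so
\begin{equation}\label{eq:v}
\|v(z)-1\|\le C\omega(z).
\end{equation}

Let $\Omega$ be the rectangle $|\re\zeta|\le\frac12$, $-\sigma/4\le\im\zeta\le M$. The scattering matrix of the pulse shifted by $\zeta$ is
\[
u(\zeta)=v(M+\zeta)\,v(M-1+\zeta)\cdots v(-M+\zeta).
\]
It is analytic near $\Omega$, and it has three properties.

First, $\|u\|\le C$ on $\Omega$, by \eqref{eq:v} and \eqref{eq:harmonic}.

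Second, on the top side of $\Omega$ each of the $2M+1$ factors is $1+O(M^{-2})$. Hence $\|u-1\|\le C/M$ there.

Third, $u$ is almost periodic across $\Omega$. For $\re\zeta=-\frac12$ we have
\[
u(\zeta+1)\,v(-M+\zeta)=v(M+1+\zeta)\,u(\zeta),
\]
and so \eqref{eq:v} gives
\[
\|u(\zeta+1)-u(\zeta)\|\le\frac{C\kappa}{M(\im\zeta+\sigma)}.
\]

By the residue theorem,
\[
u(0)-1=\oint_{\partial\Omega}\frac{u(\zeta)-1}{e^{2\pi i\zeta}-1}\,d\zeta.
\]
On the bottom side the kernel $(e^{2\pi i\zeta}-1)^{-1}$ has modulus at most $2e^{-\pi\sigma/2}$, so this side contributes $O(e^{-P})$. On the top side its modulus is at most $2$, so this side contributes $O(1/M)$. On the vertical sides the kernel has modulus at most $1$, and it takes equal values at $\zeta$ and $\zeta+1$. These two sides have opposite orientations, so together they contribute at most
\[
\frac{C\kappa}M\int_{-\sigma/4}^M\frac{dy}{y+\sigma}\le\frac{C\kappa P}M\le\frac CM.
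\]
Thus $\|u(0)-1\|\le Ce^{-P}$. By \eqref{eq:scattering},
\[
\hat B=e^{\Theta(M+\frac12)H}\,u(0)\,e^{-\Theta(-M-\frac12)H},
\]
and the lemma follows because $\Theta$ is bounded.
\end{proof}

\begin{lem}\label{lem:total}
We have $\|\hat B_{-R}\cdots\hat B_R-e^H\|\le CRe^{-P}$.
\end{lem}

\begin{proof}
Move the path of integration in $\tau_k$ to the upper semicircle $|z|=M+\frac12$. Lemma \ref{lem:f}(i) gives $|\tau_k|\le C\kappa_k$, and so $\sum_k|\tau_k|\le C$. The integral of $dz/z$ along this path is $-i\pi$. Hence Lemma \ref{lem:f}(iii) gives
\[
\sum_{|k|\le R}\tau_k=1+O(Pe^{-P}).
\]
By Lemma \ref{lem:reflectionless}, both $\hat B_k$ and $e^{\tau_kH}$ have norm at most $\exp(|\tau_k|+Ce^{-P})$. Fact \ref{fac:telescope} now shows that $\hat B_{-R}\cdots\hat B_R$ is within $CRe^{-P}$ of $\exp(H\sum_{|k|\le R}\tau_k)$, and the result follows.
\end{proof}

It remains to remove the tails. Write $\hat B_k=X_kB_kY_k$, where
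\[
\begin{aligned}
X_k&=T_k\bigl(f_k(M)\bigr)\cdots T_k\bigl(f_k(R+1)\bigr),\\
Y_k&=T_k\bigl(f_k(-R-1)\bigr)\cdots T_k\bigl(f_k(-M)\bigr).
\end{aligned}
\]

\begin{lem}\label{lem:tails}
The elements $X_{-R}$, $Y_R$ and $Y_kX_{k+1}$ are all within $Ce^{-2P}$ of $1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:f}(i) and \eqref{eq:harmonic},
\[
\sum_{|n|\le M}|f_k(n)|\le C\kappa_kP\le C.
\]
For $k=\pm R$ the sum is at most $Ce^{-\frac14\cosh(\pi R/\sigma)}\le Ce^{-2P}$. This proves the claim for $X_{-R}$ and $Y_R$.

By \eqref{eq:adjoint},
\[
Y_k^{-1}=T_{k+1}\bigl(-f_k(-M)\bigr)\cdots T_{k+1}\bigl(-f_k(-R-1)\bigr).
\]
Compare this with $X_{k+1}$ factor by factor, using Lemma \ref{lem:f}(ii) and Facts \ref{fac:trotter} and \ref{fac:telescope}. We get
\[
\|X_{k+1}-Y_k^{-1}\|\le CMe^{-4P}\le Ce^{-3P}.
\]
Since $\|Y_k\|\le C$, the claim for $Y_kX_{k+1}$ follows.
\end{proof}

Combining these lemmas, we obtain the statement used in part (a).

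\begin{prop}\label{pro:pulse}
For large $P$, the analytic pulse \eqref{eq:pulse} has weight $O(\log\log P)$ and accuracy $e^{-P/2}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:f}(i), the weight is
\[
\Lambda=\sum_{|k|\le R}\sum_{|n|\le R}|f_k(n)|\le C\sum_{|n|\le R}\frac1{|n+i\sigma|}\le C\log(2+R/\sigma)=O(\log\log P).
\]
We have
\[
\hat B_{-R}\cdots\hat B_R=X_{-R}\,B_{-R}\,(Y_{-R}X_{-R+1})\,B_{-R+1}\cdots B_R\,Y_R.
\]
This is $W$ with the $2R+2$ elements of Lemma \ref{lem:tails} inserted. By Fact \ref{fac:telescope}, it differs from $W$ by at most $Ce^\Lambda Re^{-2P}$. Lemma \ref{lem:total} therefore gives
\[
\|W-e^H\|\le CRe^{-P}+Ce^\Lambda Re^{-2P}.
\]
As $R=O(P\log P)$, this is less than $e^{-P/2}$ for large $P$.
\end{proof}

\chapter{Applications}\label{cha:applications}

Each real factor $e^{cA_j}$ is a unitary gate in a quantum simulation, or a symplectic map in a Hamiltonian integrator. This chapter draws the consequences of Theorem \ref{thm:real} in these two settings.

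\section{Hamiltonian simulation}\label{sec:simulation}

We prove Corollary \ref{cor:simulation}. Expanding the error in nested commutators follows Childs, Su, Tran, Wiebe and Zhu \cite{CSTWZ}. We give the argument because the dependence on the order matters here.

Let $W=\prod_ie^{c_iA_{j_i}}$ be the formula of Theorem \ref{thm:real}(a), with order $N=2^k-1$ and weight at most $\Lambda=2^{3k^2}$. Its generator is
\[
Z(h)=W'(h)W(h)^{-1}=\sum_ic_i\,e^{hc_1\ad A_{j_1}}\cdots e^{hc_{i-1}\ad A_{j_{i-1}}}A_{j_i}=\sum_{q\ge0}Z_qh^q.
\]
The order conditions give $Z_0=H$ and $Z_q=0$ for $0<q<N$. We claim that, in both parts of the corollary,
\begin{equation}\label{eq:Z}
\|Z_q\|\le\Lambda\beta(\Lambda\nu)^q.
\end{equation}
For (a) this follows from $\|\ad A_j\|\le2\|A_j\|$ and $\sum_i|c_i|\,\|A_{j_i}\|\le\Lambda\beta$. For (b), note that $Z_q$ is a linear combination of the commutators in \eqref{eq:comm}. By the multinomial theorem, each coefficient has modulus at most
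\[
\Lambda\Bigl(\sum_i|c_i|\Bigr)^q\big/q!\le\Lambda(m\Lambda)^q/q!,
\]
and so \eqref{eq:Z} follows from \eqref{eq:comm}.

For $0\le h\le1/(2\Lambda\nu)$, we deduce that $\|Z(h)-H\|\le2^{1-N}\Lambda\beta$. Now
\[
\frac d{dh}\bigl(e^{-hH}W(h)\bigr)=e^{-hH}\bigl(Z(h)-H\bigr)W(h),
\]
and the outer factors are unitary. Hence $\|W(h)-e^{hH}\|\le2^{1-N}\Lambda\beta h$ in the same range. Put $r=\lceil2\Lambda\nu t\rceil$ and $U=W(t/r)^r$. Then
\[
\|U-e^{tH}\|\le2^{1-N}\Lambda\beta t=2^{2+3k^2-2^k}\beta t.
\]
This is at most $\epsilon$ if $2^k\ge2+3k^2+\log_2(\beta t/\epsilon)$. The least such $k$ is $O(\log\log(\beta t/\epsilon))$. The number of factors in $U$ is at most
\[
r\,m\,2^{k^2+3k}\le m(1+\nu t)\,2^{4k^2+3k+1},
\]
which is \eqref{eq:new}.

\section{Lattice Hamiltonians}

Consider a Hamiltonian $\sum_Xh_X$ on $n$ sites. Suppose that each $h_X$ acts on at most $d$ sites, and that $\sum_{X\ni x}\|h_X\|\le g$ for every site $x$. Suppose also that the terms fall into $m$ classes, with disjoint supports within each class. Let $A_j$ be $-i$ times the sum of the $j$th class, and take $\beta=ng$.

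A nonzero nested commutator of $q$ terms acts on at most $qd$ sites. So the next commutator multiplies the total bound by at most $2qdg$. By induction \eqref{eq:comm} holds with $\mu=2dg$; this is the familiar estimate of \cite{KMS}. Each factor $e^{cA_j}$ consists of at most $n$ local gates. For fixed $m$, $d$ and $g$, and for $t\ge1$ and small $\epsilon$, Corollary \ref{cor:simulation}(b) therefore simulates the system with
\[
nt\,\exp\Bigl(O\bigl((\log\log(nt/\epsilon))^2\bigr)\Bigr)
\]
gates, each of the form $e^{-ich_X}$.

The Suzuki formulas give $(nt)^{1+o(1)}\epsilon^{-o(1)}$ gates \cite{CS}, with an overhead of the type \eqref{eq:old}. The algorithm of \cite{HHKL} has polylogarithmic overhead, which is smaller than ours, but it is not a product formula.

\section{Geometric integration}

The formal order conditions imply the same order of consistency for the flows of any smooth vector fields \cite[Chapter III]{HLW}. Theorem \ref{thm:real} therefore gives explicit symplectic methods of order $N$ for separable Hamiltonians with $N^{\log_2N+O(1)}$ force evaluations per step. The same count holds for any other structure which the partial flows preserve in both directions of time.

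\begin{rem}
These statements are asymptotic. The count in Section \ref{sec:proof real} first falls below that of the classical three step recursion near order $63$, where both are far too large to use. No attempt has been made to optimize the constants.
\end{rem}

\chapter{Conclusion}

Treating a product formula as a hard pulse turns the order conditions into the requirement that a scattering matrix be trivial. That requirement can be met by using the structure of the scattering transform, without solving the conditions one at a time. Inverting the linearized transform doubles the order at polynomial cost, and so real formulas of order $N$ need only $N^{\log_2N+O(1)}$ factors. Analyticity in a half plane controls the full transform, and so complex formulas of accuracy $\epsilon$ need only $(\log\frac1\epsilon)^{2+o(1)}$ factors.

Two questions are left open. The first is whether exact order $N$, or real accuracy $e^{-N}$, can be reached with polynomially many factors. The second is the correct power of $\log\frac1\epsilon$ in the complex case, which lies between $1$ and $2$.

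\appendix

\chapter{Background material}

\section{Polynomials and quadrature}

The first fact is Markov's inequality \cite{BE}. The second is classical.

\begin{fact}\label{fac:markov}
If $Q$ is a real polynomial of degree at most $n$, then $\max_{[-1,1]}|Q'|\le n^2\max_{[-1,1]}|Q|$.
\end{fact}

\begin{fact}\label{fac:gauss}
For every $p\ge1$ there are nodes $y_1,\dots,y_p\in(0,1)$ and weights $w_1,\dots,w_p>0$ such that $\sum_iw_i\phi(y_i)=\int_0^1\phi$ for every polynomial $\phi$ of degree at most $2p-1$.
\end{fact}

\begin{fact}\label{fac:poisson}
Let $\phi$ be entire, with $|\phi(s+iy)|\le Ce^{-\frac12\cosh(s-s_0)}$ for some $s_0\in\RR$ and all $s\in\RR$, $|y|\le\frac12$. Then for $0<h\le1$,
\[
h\sum_{k\in\ZZ}\phi(kh)=\int_\RR\phi+O(e^{-\pi/h}),
\]
uniformly in $s_0$.
\end{fact}

\begin{proof}
Moving the contour by $\pm i/2$ gives $|\hat\phi(\xi)|\le Ce^{-|\xi|/2}$. By Poisson summation the left side equals $\sum_n\hat\phi(2\pi n/h)$.
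\end{proof}

\section{Products in a Banach algebra}

We normalize the norm so that $\|1\|=1$.

\begin{fact}\label{fac:trotter}
Let $\sum_j\|A_j\|\le1$, and let $T(c)$ be $S(c)$, $\tilde S(c)$ or $e^{cH}$. Then
\[
\begin{gathered}
\|T(c)\|\le e^{|c|},\qquad\|T(c)-e^{cH}\|\le|c|^2e^{|c|},\\
\|T(c)-T(c')\|\le|c-c'|\,e^{\max(|c|,|c'|)}.
\end{gathered}
\]
\end{fact}

\begin{proof}
In each case $T(c)=1+cH+\cdots$, and the coefficient of $c^d$ has norm at most $1/d!$.
\end{proof}

\begin{fact}\label{fac:telescope}
If $\|X_i\|,\|Y_i\|\le e^{\alpha_i}$ with $\alpha_i\ge0$, then
\[
\|X_1\cdots X_r-Y_1\cdots Y_r\|\le e^{\alpha_1+\dots+\alpha_r}\sum_i\|X_i-Y_i\|.
\]
\end{fact}

\begin{proof}
Replace the factors one at a time.
\end{proof}

\end{document}
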